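# A proof of Minkowski's conjecture on products of inhomogeneous linear forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable lattice in $\mathbb R^n$ has covering radius at most $\sqrt n/2$, with equality only for rotations of $\mathbb Z^n$. This settles a conjecture of Shapira and Weiss and implies Minkowski's conjecture on products of inhomogeneous linear forms in every dimension. Both statements were known to follow from the conjecture that the cube maximizes the isotropic constant among symmetric convex bodies. We show that a slicing bound within two percent of the cube's value suffices, and we prove such a bound.

## 1. Introduction

Our main result is the following conjecture, attributed to Minkowski.

**Theorem 1.** For every $n$, every lattice $\Lambda\subset\mathbb R^n$ and every $x\in\mathbb R^n$, there is $v\in\Lambda$ with
$$\prod_{i=1}^n|x_i-v_i|\le 2^{-n}\det\Lambda .$$
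Unless $\Lambda$ is the image of $\mathbb Z^n$ under a diagonal matrix, $2^{-n}$ can be replaced by a smaller constant depending only on $\Lambda$.

In particular, a totally real number field of degree $n$ and discriminant $d_K$ has Euclidean minimum at most $2^{-n}\sqrt{d_K}$.

A lattice is *stable* if it has determinant $1$ and all its nonzero sublattices, of any rank, have determinant at least $1$. Let $R(\Lambda)=\max_y\operatorname{dist}(y,\Lambda)$ be the covering radius. We deduce Theorem 1 from the following conjecture of Shapira and Weiss [SW].

**Theorem 2.** Every stable lattice $\Lambda\subset\mathbb R^n$ satisfies $R(\Lambda)\le\sqrt n/2$. Equality holds only if $\Lambda$ is isometric to $\mathbb Z^n$.

### Previous results

Theorem 1 was known for $n\le10$. The cases $n=2,3,4,5$ are due to Minkowski, Remak, Dyson and Skubenko. The case $n=6$ is due to McMullen [Mc], using work of Woods. The cases $n=7,8$ are due to Hans-Gill, Raka and Sehmi, and $n=9,10$ to Kathuria and Raka [KR]. The proofs for $6\le n\le10$ use Woods' covering conjecture, which is false in high dimensions [RSW]. For general $n$, the classical bound is Chebotarev's $2^{-n/2}$; see [GL].

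The best bounds in high dimensions come from the slicing problem. The isotropic constant of a convex body $K\subset\mathbb R^n$ is
$$L_K=(\det\operatorname{Cov}K)^{1/2n}\,|K|^{-1/n}.$$
Let $L$ be its supremum over symmetric bodies of all dimensions. Results of Regev and Stephens-Davidowitz [RS] and Magazinov [Ma] give $R(\Lambda)\le L\sqrt{3n}$ for stable $\Lambda$. This yields the inequality of Theorem 1 with $(\sqrt3L)^n$ in place of $2^{-n}$.

Klartag and Lehec [KL] proved that $L<\infty$. They also recall the conjecture that the cube is extremal, that is, $L^2=1/12$, and its consequence for Minkowski's problem. The analogous conjecture for general bodies, with the simplex extremal, is the subject of [OA]. In the symmetric case, Kipp and Milman [KM] prove $L\le e^{-1.0704}$, which gives the constant $0.594^n$. They also announce, without proof, a computer-assisted bound $L\le e^{-1.2282}$, which would give $0.508^n$. On this route any loss in $L$ becomes an exponential loss in Theorem 1.

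We do not prove the cube conjecture. We show that the lattice structure absorbs a small loss in $L$.

### The three ingredients

For a symmetric matrix $B$, write $B[x]=\langle Bx,x\rangle$, and let $\|B\|$ be the Hilbert–Schmidt norm. Let $\Lambda^*$ be the dual lattice, and let $y$ be uniform on $\mathbb R^n/\Lambda$. Define
$$\Phi(\Lambda)=\mathbb E\operatorname{dist}(y,\Lambda)^2,\qquad T(\Lambda)=\min_{Z\in\mathcal Z(\Lambda)}\tfrac14\|I+Z\|^2,$$
where
$$\mathcal Z(\Lambda)=\{Z\text{ symmetric}: Z[w]\ge1\text{ for all }w\in\Lambda^*\setminus\{0\}\}.$$
The invariant $T$ is large when there are short dual vectors in many directions. For $\mathbb Z^n$ we have $4R^2=12\Phi=T=n$.

**Theorem A.** Every lattice satisfies $4R^2\le(1-\pi^{-2})\,12\Phi+\pi^{-2}\,T$.

**Theorem B.** Every stable lattice in $\mathbb R^n$ satisfies $12\Phi+T/9\le 10n/9$.

**Theorem C.** Every symmetric convex body satisfies $12L_K^2\le1.04$.

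Theorems A and B are the main new steps, and both are equalities for $\mathbb Z^n$. Theorem A improves the inequality $R^2\le3\Phi$ of Autissier and Magazinov (see [Ma], [Mi]) whenever $T<12\Phi$. Theorem B follows from Theorem C by a maximum principle on the space of stable lattices. This method comes from [SW] and [RS], and we add a second-order condition to it.

Theorem C is slightly weaker than the announcement in [KM], and we claim no record for its constant. We give a complete proof that needs no computer. It uses the Gaussian transport method of [OA] and [KM].

## 2. Preliminaries and deduction of the main theorems

If $M\subset\Lambda$ is a primitive sublattice, $\Lambda/M$ denotes the projection of $\Lambda$ onto $M^\perp$. A stable lattice is *strictly stable* if every sublattice of rank $1,\dots,n-1$ has determinant greater than $1$. We use the following standard facts; see [RS, Section 2].

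* **(S1)** The stable lattices form a compact subset of the space of lattices of determinant one. The strictly stable lattices form an open subset.
* **(S2)** If $\Lambda$ is stable but not strictly stable, it has a primitive sublattice $M\ne0,\Lambda$ such that $M$ and $\Lambda/M$ are stable.
* **(S3)** If $w\in\Lambda^*$ is primitive, then $\det(\Lambda\cap w^\perp)=|w|\det\Lambda$. In particular, all nonzero dual vectors of a stable lattice have length at least $1$.
* **(S4)** Every lattice $M$ has a filtration $0=M_0\subset\dots\subset M_r=M$ by primitive sublattices such that $M_j/M_{j-1}$ is $t_j$ times a stable lattice, with $t_1<\dots<t_r$.

We also use two deeper results.

* **(S5)** (Solan [So], strengthening [SW].) For every lattice $\Lambda$ of determinant one there is a positive diagonal matrix $a$ of determinant one such that $a\Lambda$ is stable.
* **(S6)** (Blichfeldt; see [GL].) For $n\le8$, every lattice of determinant one has a nonzero vector of squared length at most $2$.

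The set $\mathcal Z(\Lambda)$ is nonempty, closed and convex, so the minimizer defining $T$ is unique. Its elements are positive semidefinite, because the directions of dual vectors are dense. If $\Lambda$ is stable, then $I\in\mathcal Z(\Lambda)$ by (S3), so $T\le n$.

Let $V$ be the Voronoi cell of $\Lambda$ and let $C=\operatorname{Cov}V$, so that $\Phi=\operatorname{tr}C$. For positive definite $Q$,
$$\Phi(Q^{1/2}\Lambda)=\mathbb E\min_{v\in\Lambda}Q[y-v],\qquad T(Q^{1/2}\Lambda)=\min_{Z\in\mathcal Z(\Lambda)}\tfrac14\|I+Q^{1/2}ZQ^{1/2}\|^2. \tag{1}$$
Both are continuous in $Q$. At $Q=I$ the minimizing $Z$ is unique, and the minimizing $v$ is unique for almost every $y$. Hence both are differentiable at $Q=I$, and their derivatives are computed by holding the minimizers fixed. In particular, the gradient of the first is $C$.

**Lemma 3.** For primitive $M\subset\Lambda$, we have $\Phi(\Lambda)\le\Phi(M)+\Phi(\Lambda/M)$ and $T(\Lambda)\le T(M)+T(\Lambda/M)$.

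*Proof.* The product of the two Voronoi cells is a fundamental domain for $\Lambda$. This gives the first inequality.

If $w\in\Lambda^*$, its projection onto the span of $M$ lies in $M^*$. If that projection vanishes, then $w\in(\Lambda/M)^*$. So $Z'\oplus Z''\in\mathcal Z(\Lambda)$ whenever $Z'\in\mathcal Z(M)$ and $Z''\in\mathcal Z(\Lambda/M)$. ∎

**Proof of Theorem 2.** Theorem B says that $12\Phi\le n+(n-T)/9$. Inserting this in Theorem A gives
$$4R^2\le n-\frac{10-\pi^2}{9\pi^2}\,(n-T)\le n,$$
since $\pi^2<10$ and $T\le n$.

Equality forces $T=n$, so $I$ is the minimizer defining $T$. Suppose a unit vector $\theta$ is orthogonal to all unit vectors of $\Lambda^*$. Then $I-\varepsilon\theta\theta^{\mathsf T}\in\mathcal Z(\Lambda)$ for small $\varepsilon>0$, contradicting minimality. Thus $\Lambda^*$ contains $n$ linearly independent unit vectors. Since $\det\Lambda^*=1$, Hadamard's inequality shows that they form an orthonormal basis of $\Lambda^*$. ∎

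**Proof of Theorem 1.** The statement is invariant under diagonal maps, so by (S5) we may assume that $\Lambda$ is stable. If $v\in\Lambda$ is nearest to $x$, the AM–GM inequality and Theorem 2 give
$$\prod_i|x_i-v_i|\le(|x-v|^2/n)^{n/2}\le(R^2/n)^{n/2}\le2^{-n}.$$

The function $x\mapsto\inf_v\prod_i|x_i-v_i|$ is periodic and upper semicontinuous, so it attains its maximum. Suppose that the maximum is $2^{-n}$. By Theorem 2, $\Lambda=O\mathbb Z^n$ with $O$ orthogonal, and the maximum is attained at $O(\frac12,\dots,\frac12)$.

Equality in AM–GM then shows that every row $o$ of $O$ satisfies $\langle o,\epsilon\rangle^2=1$ for all $\epsilon\in\{\pm1\}^n$. Hence $o_jo_k=0$ for $j\ne k$. So $O$ is a signed permutation matrix and $\Lambda=\mathbb Z^n$. ∎

## 3. Proof of Theorem A

Write $\delta(y)=\operatorname{dist}(y,\Lambda)^2$. Fix $c$ with $\delta(c)=R^2$, and put
$$\Delta=3\Phi-R^2.$$
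We construct a periodic vector field $Y$ such that
$$12\Phi-4\pi^2\Delta\ \le\ 8\pi^4\,\mathbb E|Y|^2\ \le\ T. \tag{2}$$
The inequality between the outer terms is Theorem A.

### 3.1 Regularized distance functions

For $u\in\mathbb R^n$, let $\nu(u)$ be the infimum of $\mathbb E|\xi-u|^2$ over random vectors $\xi$ that take finitely many values in $\Lambda$ and have mean $u$. The function $\nu$ is nonnegative, $\Lambda$-periodic, and zero on $\Lambda$. The function $G(u)=\nu(u)+|u|^2=\inf\mathbb E|\xi|^2$ is finite and convex.

Adding two independent random lattice vectors gives
$$R^2\le\nu(u)+\nu(u')+|c-u-u'|^2\qquad(u,u'\in\mathbb R^n). \tag{3}$$
Taking for $u'$ a lattice point nearest to $c-u$, we get
$$R^2\le\nu(u)+\delta(c-u). \tag{4}$$

For $0<s<1$ define
$$\delta_s(y)=\min_u\Big(\nu(u)+\frac{|y-u|^2}{1-s}\Big),\qquad\Phi_s=\mathbb E\,\delta_s(y).$$
These are the Lasry–Lions regularizations [LL] of $\delta$, and $0\le\delta_s\le\delta$. The expression being minimized equals
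$$G(u)+\frac{s}{1-s}\Big|u-\frac ys\Big|^2-\frac{|y|^2}{s}. \tag{5}$$
So the minimizer $u_s(y)$ is unique and continuous in $(s,y)$. Put
$$p_s(y)=\frac{y-u_s(y)}{1-s},\qquad P_s(y)=s(1-s)\,p_s(y).$$
These fields are periodic, and $|P_s|\le R$. Differentiating the minimum gives
$$\nabla\delta_s=2p_s,\qquad\partial_s\delta_s=|p_s|^2,\qquad\Phi_s'=\mathbb E|p_s|^2. \tag{6}$$

By (5), $u_s(y)$ is the value at $y/s$ of the proximal map of a convex function. Such a map is $1$-Lipschitz and is the gradient of a convex function [Mo]. Hence $\Pi_s=s\nabla u_s$ is symmetric with $0\le\Pi_s\le I$ almost everywhere. Since $P_s$ is periodic,
$$\nabla P_s=sI-\Pi_s,\qquad\mathbb E\,\Pi_s=sI. \tag{7}$$

**Lemma 4.** For $0<s<1$,
$$R^2\le\Phi_s+\Phi_{1-s},\qquad\Phi_s\le(1+s)\Phi+\frac{s\Delta}{2(1-s)}.$$

*Proof.* Apply (3) with $u=u_s(y)$ and $u'=u_{1-s}(c-y)$, and use $|a+b|^2\le|a|^2/(1-s)+|b|^2/s$. This gives $R^2\le\delta_s(y)+\delta_{1-s}(c-y)$. Averaging over $y$ proves the first inequality.

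For the second, let $X(y)$ be $y$ minus its nearest lattice point, with ties broken periodically. For uniform $y$, the vector $X(y)$ is uniform on $V$ and has mean zero. Put
$$\rho(z)=\mathbb E\langle X(y),X(y+z)\rangle.$$
The random lattice vector $z-X(y+z)+X(y)$ has mean $z$. Together with (4), this gives
$$2\Phi-2\rho(z)\ge\nu(z)\ge R^2-\delta(c-z). \tag{8}$$

Let $X_1,X_2$ be independent and uniform on $V$. Put $X_3=X(c-X_1+X_2)$ and $z=s(X_1-X_2)$. The vectors $X_1,X_2,X_3$ are uniform on $V$ and pairwise independent. Modulo $\Lambda$ we have $c-z\equiv X_3+(1-s)(X_1-X_2)$, so
$$\mathbb E\,\delta(c-z)\le\Phi+2(1-s)^2\Phi.$$
By (8),
$$\mathbb E\,\rho\big(s(X_1-X_2)\big)\le(1-s)^2\Phi+\Delta/2. \tag{9}$$

For fixed $y$, let $\xi$ be the lattice point nearest to $y+sX_1$. Then $y-\xi=X(y+sX_1)-sX_1$, which has mean $\mu(y)=\mathbb E_{X_1}X(y+sX_1)$. Taking $u=y-\mu(y)$ in the definition of $\delta_s$ gives
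$$\delta_s(y)\le\mathbb E_{X_1}|y-\xi|^2+\frac{s}{1-s}|\mu(y)|^2.$$
Now let $y$ be uniform. Then $X(y+sX_1)$ is independent of $X_1$, so the first term has mean $(1+s^2)\Phi$. The mean of $|\mu(y)|^2$ is the left side of (9). Since $1+s^2+s(1-s)=1+s$, the second inequality follows. ∎

**Lemma 5.** For $0<s<t<1$, at every point $y$,
$$2\langle P_s,P_t\rangle\ge s(1-t)\Big(\delta_t-\delta_s+s(1-s)|p_s|^2+t(1-t)|p_t|^2\Big).$$

*Proof.* The strong convexity of (5), with parameter $t$, gives
$$\nu(u_s)+\frac{|y-u_s|^2}{1-t}\ge\delta_t+\frac{t}{1-t}|u_s-u_t|^2.$$
Substitute $\nu(u_s)=\delta_s-(1-s)|p_s|^2$ and $u_s-u_t=(1-t)p_t-(1-s)p_s$, and expand. The result is
$$2t(1-s)\langle p_s,p_t\rangle\ge\delta_t-\delta_s+s(1-s)|p_s|^2+t(1-t)|p_t|^2.$$
Multiply by $s(1-t)$. ∎

### 3.2 The vector field

Define
$$Y(y)=\int_0^1\sin(\pi s)\,P_s(y)\,ds.$$
The weight is chosen so that $Y$ is a pure sine wave when $\Lambda=\mathbb Z$. For that lattice, every inequality below is an equality.

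**The upper bound in (2).** By (6) and (7), $Y$ is Lipschitz and is the gradient of a periodic function. So its Fourier series has the form
$$Y=\sum_{w\in\Lambda^*\setminus\{0\}}c_w\,w\,e^{2\pi i\langle w,y\rangle},\qquad c_w\in\mathbb C.$$
Let $Z$ be the minimizer defining $T$, and put $B=(I+Z)/2$. Then $\operatorname{tr}B^2=T$, and $B[w]\ge(|w|^2+1)/2\ge|w|$ for every nonzero $w\in\Lambda^*$. By Parseval's identity,
$$\mathbb E\operatorname{tr}(B\,\nabla Y\,B\,\nabla Y)=4\pi^2\sum_w|c_w|^2B[w]^2\ge4\pi^2\,\mathbb E|Y|^2. \tag{10}$$

Since $B\Pi_sB\ge0$ and $\Pi_t\le I$, we have $\mathbb E\operatorname{tr}(B\Pi_sB\Pi_t)\le sT$. By symmetry this quantity is also at most $tT$. Hence (7) gives
$$\mathbb E\operatorname{tr}(B\,\nabla P_s\,B\,\nabla P_t)\le(\min(s,t)-st)\,T.$$
The kernel on the right is the Green function of $-d^2/ds^2$ on $[0,1]$, so
$$\int_0^1(\min(s,t)-st)\sin(\pi t)\,dt=\pi^{-2}\sin(\pi s). \tag{11}$$
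The left side of (10) is therefore at most $T/(2\pi^2)$. This proves the upper bound.

**The lower bound in (2).** By Lemma 5 and (6),
$$\mathbb E|Y|^2\ge\iint_{s<t}\sin(\pi s)\sin(\pi t)\,s(1-t)\Big(\int_s^t\Phi_r'\,dr+s(1-s)\Phi_s'+t(1-t)\Phi_t'\Big)ds\,dt.$$
All terms are nonnegative. By Tonelli's theorem and (11), the right side equals $\int_0^1\omega(r)\Phi_r'\,dr$, where
$$\omega(r)=a(r)\,a(1-r)+\frac{r(1-r)\sin^2(\pi r)}{\pi^2},\qquad a(r)=\int_0^rs\sin(\pi s)\,ds=\frac{\sin\pi r-\pi r\cos\pi r}{\pi^2}.$$
We have $\omega(0)=\omega(1)=0$, and differentiation gives
$$\omega'(r)=\frac2\pi\,r(1-r)\sin(2\pi r).$$
Since $\Phi_r$ is bounded, we may integrate by parts:
$$\mathbb E|Y|^2\ge\frac2\pi\int_0^{1/2}r(1-r)\sin(2\pi r)\,(\Phi_{1-r}-\Phi_r)\,dr.$$
Lemma 4 gives
$$\Phi_{1-r}-\Phi_r\ge R^2-2\Phi_r\ge(1-2r)\Phi-\frac{\Delta}{1-r}.$$
Finally,
$$\int_0^{1/2}r(1-r)(1-2r)\sin(2\pi r)\,dr=\frac3{4\pi^3},\qquad\int_0^{1/2}r\sin(2\pi r)\,dr=\frac1{4\pi}.$$
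Hence $\mathbb E|Y|^2\ge3\Phi/(2\pi^4)-\Delta/(2\pi^2)$. This proves (2), and with it Theorem A. ∎

## 4. Stretching a lattice along a dual vector

A primitive dual vector splits the lattice into parallel layers. The next lemma bounds $\Phi$ from below as the layers are pulled apart.

**Lemma 6.** Let $n\ge2$ and let $w\in\Lambda^*$ be primitive. Put $\theta=w/|w|$, $d=1/|w|$ and $M=\Lambda\cap\theta^\perp$. For $q\ge1$, let $Q_q=I+(q-1)\theta\theta^{\mathsf T}$. Then
$$\Phi(Q_q^{1/2}\Lambda)\ge\Phi(\Lambda)+(q-1)\frac{d^2}{12}+\Big(1-\frac1q\Big)\Big(C[\theta]-\frac{d^2}{12}\Big), \tag{12}$$
$$\Phi(M)\ge\Phi(\Lambda)+C[\theta]-\frac{d^2}6. \tag{13}$$

*Proof.* Write $\Lambda=M+\mathbb Z(b+d\theta)$ with $b\perp\theta$, and write $y=x+t\theta$ with $x\perp\theta$. Put $a_j(x)=\operatorname{dist}(x-jb,M)^2$. Then
$$\min_{v\in\Lambda}Q_q[y-v]=\min_{j\in\mathbb Z}\big(a_j(x)+q(t-jd)^2\big).$$

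Define $\bar a_j(x)$ so that $j\mapsto\bar a_j+(jd)^2$ is the greatest convex minorant of the sequence $j\mapsto a_j+(jd)^2$. Then $0\le\bar a_j\le a_j$. Taking the convex minorant commutes with adding affine functions of $j$, so $\bar a_j(x)=\bar a_0(x-jb)$. Thus the sequence $(\bar a_j)$ is stationary when $x$ is uniform on $\theta^\perp/M$.

Consider the $\Lambda$-periodic function
$$F_q(y)=\min_j\big(\bar a_j(x)+q(t-jd)^2\big).$$
It is at most $\min_vQ_q[y-v]$. Equality holds for $q=1$, because passing to the convex minorant does not change the minimum of a sequence plus an affine function.

For $q\ge1$, the sequence minimized in $F_q$ is convex in $j$. Hence the index $j$ is a minimizer exactly when $t_{j-1}\le t\le t_j$, where
$$t_j=(j+\tfrac12)d+\frac{\eta_j}q,\qquad\eta_j=\frac{\bar a_{j+1}-\bar a_j}{2d}.$$
The points with $t_{-1}<t\le t_0$ and $x$ in a fundamental domain of $M$ form a fundamental domain of $\Lambda$.

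Put $\kappa=\mathbb E_x\eta_0^2$. Stationarity gives
$$\frac1d\,\mathbb E_x\int_{t_{-1}}^{t_0}t^2\,dt=\frac1{3d}\,\mathbb E_x\Big[\Big(\frac d2+\frac{\eta_0}q\Big)^3-\Big(-\frac d2+\frac{\eta_0}q\Big)^3\Big]=\frac{d^2}{12}+\frac\kappa{q^2}, \tag{14}$$
and also
$$\frac1d\,\mathbb E_x\big[\bar a_0(t_0-t_{-1})\big]=\mathbb E_x\bar a_0-\frac{\mathbb E_x[(\bar a_1-\bar a_0)\eta_0]}{qd}=\mathbb E_x\bar a_0-\frac{2\kappa}q.$$
Therefore
$$\Phi(Q_q^{1/2}\Lambda)\ge\mathbb EF_q=\mathbb E_x\bar a_0+\frac{qd^2}{12}-\frac\kappa q, \tag{15}$$
with equality at $q=1$.

For $q=1$, the layer containing the lattice point nearest to $y$ is a minimizing index in $F_1(y)$. That index is unique for almost every $y$. So (14) at $q=1$ says that $C[\theta]=d^2/12+\kappa$.

Now (12) follows from (15). Inequality (13) follows from (15) at $q=1$ and from $\mathbb E_x\bar a_0\le\mathbb E_xa_0=\Phi(M)$. ∎

## 5. Proof of Theorem B

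In this section we assume Theorem C. The first assertion of the next proposition follows the argument of [RS].

**Proposition 7.** Every stable lattice in $\mathbb R^n$ satisfies $12\Phi\le1.04\,n$. If $n\le8$, then $12\Phi\le n$.

*Proof.* We use induction on $n$. The case $n=1$ is clear. Let $\Lambda$ maximize $\Phi$ among stable lattices. If $\Lambda$ is not strictly stable, then (S2), Lemma 3 and the induction hypothesis finish the proof.

Otherwise $\Lambda$ is a local maximum among lattices of determinant one. Then the gradient $C$ is a multiple of the identity, say $12C=gI$. Since $|V|=1$, Theorem C gives
$$12\Phi/n=g=12L_V^2\le1.04.$$

Now let $n\le8$ and suppose that $g>1$. Let $w$ be a shortest nonzero dual vector. By (S3) and (S6), $D=|w|^{-2}$ lies in $[\frac12,1]$. By (13), the lattice $M=\Lambda\cap w^\perp$ satisfies
$$12\Phi(M)\ge(n+1)g-2D>n+1-2D.$$

Apply (S4) to $M$, and let $k_j$ be the rank of $M_j/M_{j-1}$. Stability of $\Lambda$ gives $t_j\ge t_1\ge1$, and (S3) gives $\prod_jt_j^{2k_j}=1/D$. By Lemma 3 and the induction hypothesis,
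$$12\Phi(M)\le\sum_jk_jt_j^2\le(n-1)+\Big(\prod_jt_j^{2k_j}-1\Big)=n-2+\frac1D.$$
Hence $2D+1/D>3$, which is false on $[\frac12,1]$. ∎

We now prove Theorem B by induction on $n$. Put $F=12\Phi+T/9$. For $n\le8$, the theorem follows from Proposition 7 and $T\le n$.

Let $n\ge9$, and let $\Lambda$ maximize $F$ among stable lattices. As above, we may assume that $\Lambda$ is strictly stable, so it is a local maximum among lattices of determinant one. We will show that
$$T\le0.79^2\,n. \tag{16}$$
This completes the proof, because Proposition 7 then gives
$$F\le\Big(1.04+\frac{0.6241}9\Big)n<1.11\,n<\frac{10n}9.$$

**Step 1: choosing a dual vector.** Let $Z$ be the minimizer defining $T$. Its optimality means that
$$\operatorname{tr}\big((I+Z)Y\big)\ge0\quad\text{whenever }Z+Y\in\mathcal Z(\Lambda). \tag{17}$$
Put $z_1=\operatorname{tr}Z/n$ and $z_2=\operatorname{tr}Z^2/n$. Both are positive. Call $w\in\Lambda^*$ *active* if $Z[w]=1$.

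Suppose that $\sigma>0$ satisfies $\sigma|w|^2\ge1$ for every active $w$. Only finitely many nonzero dual vectors have $\sigma|w|^2<1$, and these are inactive. So $Z+\varepsilon(\sigma I-Z)\in\mathcal Z(\Lambda)$ for small $\varepsilon>0$. By (17),
$$z_1+z_2\le\sigma(1+z_1).$$
In particular active vectors exist, since otherwise we could let $\sigma\to0$.

Let $w$ be a shortest active vector. It is primitive, since $Z[w/k]<1$ for $k\ge2$. Put $\theta=w/|w|$ and $D=|w|^{-2}\le1$. Taking $\sigma=D$ gives
$$(1+z_1)^2\le1+2z_1+z_2\le(1+D)(1+z_1).$$
It follows that
$$z_1\le D,\qquad z_1+z_2\le D+D^2,\qquad z_2\le D,\qquad T\le n\Big(\frac{1+D}2\Big)^2. \tag{18}$$
To prove (16), it is therefore enough to show that $D\le0.58$.

Because $w$ is active, we can write $Z\theta=D\theta+\zeta$ with $\zeta\perp\theta$, and
$$Y[\theta]\ge0\quad\text{whenever }Z+Y\in\mathcal Z(\Lambda). \tag{19}$$

**Step 2: lower bounds along a deformation.** Let
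$$Q=\exp\big(\varepsilon(\theta\theta^{\mathsf T}-I/n)\big),\qquad\Lambda_\varepsilon=Q^{1/2}\Lambda.$$
These lattices have determinant one. Put $\bar g=12\Phi(\Lambda)/n$ and $g=12C[\theta]$. For $\varepsilon\ge0$, inequality (12) gives
$$12\Phi(\Lambda_\varepsilon)\ge U(\varepsilon):=e^{-\varepsilon/n}\big(n\bar g+(e^\varepsilon-1)D+(1-e^{-\varepsilon})(g-D)\big). \tag{20}$$

For $T$, put $J(\varepsilon)=\|I+Q^{1/2}ZQ^{1/2}\|^2$. Explicitly,
$$J(\varepsilon)=n+2e^{-\varepsilon/n}\big(nz_1+(e^\varepsilon-1)D\big)+e^{-2\varepsilon/n}\big(nz_2+(e^{2\varepsilon}-1)D^2+2(e^\varepsilon-1)|\zeta|^2\big).$$
For any competitor $Z+Y\in\mathcal Z(\Lambda)$,
$$\|I+Q^{1/2}(Z+Y)Q^{1/2}\|^2=J(\varepsilon)+2\operatorname{tr}\big(Y(Q+QZQ)\big)+\operatorname{tr}(QYQY). \tag{21}$$
Expanding in $\varepsilon$, we have
$$Q+QZQ=\Big(1-\frac{2\varepsilon}n\Big)(I+Z)+\varepsilon(1+2D)\,\theta\theta^{\mathsf T}+\varepsilon N+O(\varepsilon^2),$$
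where
$$N=\theta\zeta^{\mathsf T}+\zeta\theta^{\mathsf T}+I/n,\qquad\|N\|^2=2|\zeta|^2+1/n.$$

For small $\varepsilon\ge0$, the first two terms of this expansion contribute nonnegatively to (21), by (17) and (19). Also $\operatorname{tr}(QYQY)\ge(1-O(\varepsilon))\|Y\|^2$. The implied constants do not depend on $Y$. Minimizing the remaining quadratic expression over all $Y$ and using (1), we obtain
$$4T(\Lambda_\varepsilon)\ge J(\varepsilon)-\varepsilon^2\|N\|^2-O(\varepsilon^3). \tag{22}$$

**Step 3: the conditions at a maximum.** The function $F(\Lambda_\varepsilon)$ is differentiable at $0$ and has a local maximum there. Its derivative is $g-\bar g+J'(0)/36=U'(0)+J'(0)/36$. Setting this equal to zero gives
$$g=\bar g+\tfrac1{18}\big(z_1+z_2-D-D^2-|\zeta|^2\big). \tag{23}$$

The lower bound for $F(\Lambda_\varepsilon)$ given by (20) and (22) agrees with it to first order at $0$. Its second-order term must therefore be nonpositive:
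$$U''(0)+\tfrac1{36}\big(J''(0)-2\|N\|^2\big)\le0.$$
Direct differentiation gives
$$U''(0)=2D-g\Big(1+\frac2n\Big)+\frac{\bar g}n,$$
$$\tfrac12J''(0)-\|N\|^2=D+2D^2-|\zeta|^2+\frac{z_1+2z_2-2D-4D^2-4|\zeta|^2-1}n.$$
Substituting (23), we arrive at
$$2D+\frac E{18}\le\bar g\Big(1+\frac1n\Big),\qquad E=2D+3D^2-z_1-z_2-\frac{1+z_1+2D^2+2|\zeta|^2}n. \tag{24}$$

Since $D^2+2|\zeta|^2\le\|Z\|^2=nz_2$, the bounds (18) give
$$E\ge2D^2-\frac{1+D+D^2}n\ge2D^2-\frac13.$$
If $D\le\frac12$, we are done. Otherwise $E>0$, and (24) and Proposition 7 give
$$D\le\frac12\cdot1.04\cdot\frac{10}9<0.58.$$
This proves (16), and with it Theorem B. ∎

## 6. Proof of Theorem C

Call a random vector $X$ in $\mathbb R^n$ *regular* if it has density $e^{-W}$, where $W$ is smooth and even and $\alpha I\le\nabla^2W\le\beta I$ for some $\alpha,\beta>0$. Let $h$ denote differential entropy. We will show that every regular $X$ satisfies
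$$h(X)-\tfrac12\log\det\operatorname{Cov}X\ge1.223\,n. \tag{25}$$

This implies Theorem C. Let $K=-K$, and let $\gamma_\varepsilon$ be the Gaussian density with covariance $\varepsilon I$. The probability densities proportional to $e^{-\varepsilon|x|^2}(1_K*\gamma_\varepsilon)$ are regular. As $\varepsilon\to0$, they converge almost everywhere to the uniform density on $K$, under a common Gaussian majorant. So their entropies and covariances converge, and (25) gives $12L_K^2\le12e^{-2.446}<1.04$.

### 6.1 Gaussian transport

Let $\gamma$ be the standard Gaussian measure. Let $\nabla\varphi$ be the Brenier map from $\gamma$ to the law of a regular $X$, and put $A=\nabla^2\varphi$. Expectations of functions of $A$ are taken under $\gamma$. By uniqueness of the Brenier map, $\nabla\varphi$ is odd and $A$ is even. We use three known facts.

* The Brenier map is a smooth diffeomorphism. This is Caffarelli's regularity theory; see [CF].
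* Let $P$ be positive definite, and let $A_P$ be the matrix field associated with $PX$. Then
$$\beta^{-1/2}P\le A_P\le\alpha^{-1/2}P. \tag{26}$$
This follows from the matrix form of Caffarelli's contraction theorem [CP], applied to the map and to its inverse. That theorem states that if the source potential has Hessian at most $S_0^{-1}$, the target potential has Hessian at least $S_1^{-1}$, and the positive definite matrices $S_0,S_1$ commute, then the Brenier potential has Hessian at most $S_0^{-1/2}S_1^{1/2}$.
* If the Hermite expansion of $u$ involves only degrees at least $\ell$, then $\mathbb Eu^2\le\ell^{-1}\mathbb E|\nabla u|^2$. In particular, $\operatorname{Var}u\le\frac12\mathbb E|\nabla u|^2$ for even $u$.

For a matrix field $B$, write $|\nabla B|^2=\sum_l\|\partial_lB\|^2$. The cases $k(a)=1$ and $k(a)=a^2$ of the next lemma are in [KM].

**Lemma 8.** Let $k:(0,\infty)\to(0,\infty)$ be smooth and nondecreasing. Let $f'(a)=\sqrt{k(a)}/a$ and $m(a)=\int_0^1k(ta)\,dt$. Then
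$$\mathbb E|\nabla f(A)|^2\le\mathbb E\operatorname{tr}m(A).$$

*Proof.* The change of variables formula reads $\log\det A=W(\nabla\varphi)-|x|^2/2+\text{const}$. Differentiating twice gives
$$\mathcal LA=\Gamma+A\,(\nabla^2W)(\nabla\varphi)\,A-I\ \ge\ \Gamma-I, \tag{27}$$
where $\mathcal L$ acts entrywise and
$$\Gamma_{ij}=\operatorname{tr}(A^{-1}\partial_iA\,A^{-1}\partial_jA),\qquad\mathcal Lu=\operatorname{tr}(A^{-1}\nabla^2u)-\langle(\nabla W)(\nabla\varphi),\nabla u\rangle.$$
The cofactor matrix of $A$ is divergence free. Hence $\mathbb E[v\,\mathcal Lu]=-\mathbb E\langle A^{-1}\nabla u,\nabla v\rangle$ for compactly supported smooth $v$.

Let $0\le\chi\le1$ be a smooth cutoff function. Pair (27) with $\chi^2m(A)\ge0$ and integrate by parts. By (26) the spectrum of $A$ stays in a compact subset of $(0,\infty)$, so we get
$$\mathbb E[\chi^2S]\le\mathbb E\operatorname{tr}m(A)+C_0\,\mathbb E\big[\chi\,|\nabla\chi|\,|\nabla A|\big], \tag{28}$$
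where $C_0$ does not depend on $\chi$ and
$$S=\operatorname{tr}(m(A)\Gamma)+\sum_{p,q}(A^{-1})_{pq}\operatorname{tr}\big(\partial_p(m(A))\,\partial_qA\big).$$

At a given point, choose orthonormal coordinates in which $A=\operatorname{diag}(a_1,\dots,a_n)$. Write $f[a,b]$ for the divided difference of $f$, so that $\partial_l(f(A))_{ij}=f[a_i,a_j]\,\varphi_{ijl}$.

Let $H(a)=a\,m(a)=\int_0^ak$. This function is convex, and $H[a,b]=m(a)+b\,m[a,b]$. Put $c_{ijl}=\varphi_{ijl}^2/(a_ia_ja_l)$, which is symmetric in its three indices. Then
$$S=\sum_{i,j,l}\varphi_{ijl}^2\Big(\frac{m(a_i)}{a_ja_l}+\frac{m[a_i,a_j]}{a_l}\Big)=\sum_{i,j,l}c_{ijl}\,a_i\,H[a_i,a_j].$$
Exchanging $i$ and $l$ and using the convexity of $H$, we find
$$\sum c_{ijl}(a_i-a_l)H[a_i,a_j]=\tfrac12\sum c_{ijl}(a_i-a_l)\big(H[a_i,a_j]-H[a_l,a_j]\big)\ge0.$$
The Cauchy–Schwarz inequality, applied to $\int_a^b\sqrt{k(t)}\,dt/t$, gives $f[a,b]^2\le H[a,b]/(ab)$. Therefore
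$$S\ge\sum_{i,j,l}\varphi_{ijl}^2\,\frac{H[a_i,a_j]}{a_ia_j}\ge|\nabla f(A)|^2.$$

In particular $S\ge c_0|\nabla A|^2$ for some $c_0>0$. So the last term of (28) is at most $C_1\|\nabla\chi\|_\infty(\mathbb E[\chi^2S])^{1/2}$. Letting $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$ gives $\mathbb ES\le\mathbb E\operatorname{tr}m(A)$. ∎

The next estimate is proved in [KM] in the position $\mathbb EA=I$. We need it in every position.

**Lemma 9.** Every regular $X$ satisfies
$$(\det\operatorname{Cov}X)^{1/2n}\le\sqrt{\tfrac{16}{15}}\cdot\tfrac1n\,\mathbb E\operatorname{tr}A.$$

*Proof.* For a matrix $P$, let $\mathcal N(P)$ be the maximum of $\mathbb E\langle PX,\mathsf G\rangle$ over all couplings of $X$ with a standard Gaussian vector $\mathsf G$. This is a norm on matrices. Gaussian integration by parts gives $\mathcal N(I)=\mathbb E\operatorname{tr}A$.

Replacing $X$ by $PX$ with $\det P=1$ does not change the left side of the claim. So we may assume that $I$ minimizes $\mathcal N$ among matrices of determinant one. The optimal coupling is unique, so $\mathcal N$ is differentiable at $I$ with gradient $\mathbb EA$. Hence $\mathbb EA=\lambda I$ for some $\lambda>0$.

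Let $v=\mathbb E\|A-\lambda I\|^2$. Since $A$ is even, Lemma 8 with $k(a)=a^2$ gives
$$v\le\tfrac12\mathbb E|\nabla A|^2\le\tfrac16\mathbb E\operatorname{tr}A^2=\tfrac16(n\lambda^2+v).$$
So $v\le n\lambda^2/5$. The field $\nabla\varphi(x)-\lambda x$ is odd and orthogonal to linear functions, so it involves only Hermite degrees at least $3$. Therefore
$$\operatorname{tr}\operatorname{Cov}X\le n\lambda^2+\frac v3\le\frac{16}{15}\,n\lambda^2.$$
The AM–GM inequality finishes the proof. ∎

### 6.2 A nonlinear position

Let $j(a)=a-1-\log a$, and define
$$k(a)=\frac{(a-1)^2}{2j(a)}=\Big(\int_0^1\frac{2t\,dt}{1-t+ta}\Big)^{-1},\qquad f(a)=\frac{a-1}{\sqrt{k(a)}}.$$
The function $k$ is a harmonic mean of positive nondecreasing affine functions. So it is smooth, nondecreasing and concave, and $k(1)=1$. We have $f^2=2j$, and hence $f'(a)=\sqrt{k(a)}/a$. Thus Lemma 8 applies to $k$ and $f$.

**Lemma 10.** For every regular $X$ there is a positive definite $P$ with $\mathbb Ef(A_P)=0$.

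*Proof.* For symmetric $B$, put $\Psi(B)=\mathbb Ef(A_{e^B})$. We first check that $\Psi$ is continuous.

Let $P_i\to P$. By (26) and Lemma 8, the fields $A_{P_i}$ are bounded in $H^1(\gamma)$, so they are precompact in $L^2(\gamma)$. The Brenier maps are uniformly Lipschitz and converge in measure, by the stability of optimal transport [Vi, Corollary 5.23]. So the only possible limit of $A_{P_i}$ is $A_P$. Together with (26), this gives continuity.

The logarithm is operator monotone. By (26), the operator norm of $\log A_{e^B}-B$ is therefore at most a constant $c_1$ independent of $B$. If $a_i$ are the eigenvalues of $A_{e^B}$ at any point, then
$$\operatorname{tr}\big(Bf(A_{e^B})\big)\ge\sum_i\big(|\log a_i|-c_1\big)\,|f(a_i)|.$$
Each summand is bounded below and tends to infinity with $|\log a_i|$. Hence $\operatorname{tr}(B\Psi(B))>0$ whenever $\|B\|$ is large. By Brouwer's fixed point theorem, $\Psi$ has a zero. ∎

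**Proof of (25).** The left side of (25) is invariant under invertible linear maps, so we may assume that $\mathbb Ef(A)=0$. Since $f(A)$ is even, Lemma 8 gives
$$2\,\mathbb E\operatorname{tr}j(A)=\mathbb E\|f(A)\|^2\le\tfrac12\,\mathbb E\operatorname{tr}m(A).$$

Put $\bar a=\frac1n\mathbb E\operatorname{tr}A$ and $\sigma=(1-m(1))/4$. The function $m$ is concave, and $m'(1)=k(1)-m(1)=4\sigma$. Bounding $m$ by its tangent at $1$ gives
$$\tfrac1n\mathbb E\operatorname{tr}j(A)\le\tfrac14-\sigma+\sigma(\bar a-1).$$
Since $\max_{a>0}\big(\sigma(a-1)-j(a)\big)=-\sigma-\log(1-\sigma)$, it follows that
$$\log\bar a-\tfrac1n\mathbb E\log\det A=\tfrac1n\mathbb E\operatorname{tr}j(A)-j(\bar a)\le\tfrac14-2\sigma-\log(1-\sigma). \tag{29}$$

Because $k$ is concave, the midpoint rule overestimates its integral:
$$m(1)\le\frac{k(\frac14)+k(\frac34)}2=\frac9{64(\log4-\frac34)}+\frac1{64(\log\frac43-\frac14)}<0.636.$$
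So $0.091<\sigma<\frac14$. The right side of (29) decreases in $\sigma$ on this range, so it is less than $0.068-\log0.909<0.1635$.

Finally, $h(X)=\frac n2\log(2\pi e)+\mathbb E\log\det A$. Lemma 9 and (29) give
$$\frac1n\Big(h(X)-\tfrac12\log\det\operatorname{Cov}X\Big)\ge\tfrac12\log(2\pi e)-\tfrac12\log\tfrac{16}{15}-0.1635>1.4189-0.0323-0.1635>1.223.$$
This proves (25) and Theorem C, and completes the proofs of Theorems 1 and 2. ∎
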